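\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cL}{{\mathcal L}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spec}{sp}

\title[Localization at all energies and limit periodicity]{Double peaks, localization at all energies, and analytic limit periodic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct limit periodic potentials on the real line such that every Schr\"odinger operator in the hull has a complete system of exponentially decaying eigenfunctions, and the Lyapunov exponent is positive at every energy. These potentials are dense among the limit periodic ones. They can be entire and arbitrarily small.
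\end{abstract}

\maketitle

\section{Introduction and main results}
\label{intro}

Let $V$ be a bounded continuous real function on the line, and let
$$
H_V=-\frac{d^2}{dx^2}+V
$$
act in $L^2(\RR)$. The \emph{hull} of $V$ is the uniform closure of the set of its translates. The potential is \emph{almost periodic} if the hull is compact. It is \emph{limit periodic} if it is a uniform limit of periodic functions. For almost periodic $V$ the Lyapunov exponent is
$$
\cL(E)=\lim_{x\to\infty}\frac1x\log\|A_E(x)\|,
$$
where $A_E(x)$ is the transfer matrix of $-u''+Wu=Eu$ over $[0,x]$. For each $E$ the limit exists and is the same for Haar almost every $W$ in the hull.

The letter $E$ is reserved for a real energy, and $M\geq1$ for a bound on $|E|$. A \emph{harmonic} is a function $a\cos(\xi x+\theta)$, with amplitude $a\geq0$ and frequency $\xi\geq0$.

Regular almost periodic potentials are expected to be transparent at high energy. The classical result is due to Eliasson \cite{El}, who completed the work of Dinaburg and Sinai \cite{DS}.

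\begin{theorem}
\label{classical}
Let $V(x)=F(\omega x)$, where $F$ is real analytic on a finite dimensional torus and the vector $\omega$ is Diophantine. Then the spectrum of $H_V$ is purely absolutely continuous above some energy.
\end{theorem}

So for these potentials localization, as in \cite{FSW}, is confined to a bounded range of energies.

\smallskip
\noindent{\it Example}. The random Markov potentials of Goldsheid, Molchanov and Pastur \cite{GMP} behave in the opposite way. Almost surely their whole spectrum is pure point.
\smallskip

Can an almost periodic potential on $\RR$ localize all states, as a random one does? In 1984 Molchanov and Chulaevsky \cite{MC} announced limit periodic examples with pure point spectrum, in which the Lyapunov exponent \emph{vanishes} on the spectrum. As far as we know, no proof has appeared. What has been proved for limit periodic potentials on $\RR$ is that absolutely continuous spectrum is dense \cite{AS}, and singular continuous spectrum is generic \cite{DFL}.

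More is known on the lattice $\ZZ$, where the spectrum is bounded. P\"oschel \cite{P} obtained uniform localization for some large limit periodic potentials, and Damanik and Gan \cite{DGa} showed that it holds throughout the hull. Avila \cite{A} proved that a positive Lyapunov exponent is dense. Damanik and Gorodetski \cite{DGo} proved that pure point spectrum is dense. See \cite{DF} for a survey.

We want the following property on the whole energy axis: the operator has an orthonormal basis of eigenfunctions $\psi_k$, with eigenvalues $E_k$ and centers $x_k\in\RR$, and for every $M$
\begin{equation}
\label{ule}
|\psi_k(x)|\leq C_M\,e^{-\gamma_M|x-x_k|}\quad\text{whenever } |E_k|\leq M.
\end{equation}

\begin{theorem}
\label{main}
Let $V_0$ be continuous and periodic, let $\varepsilon>0$, and let $\Phi:[0,\infty)\to[1,\infty)$ be any nondecreasing function. There is a potential
\begin{equation}
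\label{series}
V(x)=V_0(x)+\sum_{n}a_n\cos(\xi_nx+\theta_n),\qquad \sum_n a_n\Phi(\xi_n)<\varepsilon,
\end{equation}
with periodic partial sums, and there are constants $C_M<\infty$, $\gamma_M>0$, such that the following holds. For every $W$ in the hull of $V$, the operator $H_W$ has an orthonormal basis of eigenfunctions satisfying \eqref{ule}. Moreover, $\cL(E)\geq\gamma_M$ for $|E|\leq M$.
\end{theorem}

\begin{theorem}
\label{second}
For the potential constructed in Theorem \ref{main}, every $W$ in its hull, and every Borel function $F$ with $|F|\leq1$ which vanishes off $[-M,M]$,
\begin{equation}
\label{dyn}
\|1_{[x,x+1]}\,F(H_W)\,1_{[y,y+1]}\|\leq C'_M\,e^{-\gamma_M|x-y|/2},\qquad x,y\in\RR.
\end{equation}
The spectrum of $H_V$ has zero Lebesgue measure and no isolated points.
\end{theorem}

In particular, localization at all energies and for all phases is dense among limit periodic potentials on $\RR$. If we take $V_0=0$ and $\Phi(\xi)=e^{\xi^2}$, then $V$ is entire and bounded in every horizontal strip. So no amount of smoothness or smallness extends Theorem \ref{classical} to general almost periodic potentials. Our examples differ from those announced in \cite{MC}, and we make no claim about localization with zero exponent.

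\section{Dynamical localization from the decay of eigenfunctions}
\label{dynamical}

The passage from \eqref{ule} to \eqref{dyn} is standard, compare \cite{RJLS}. Let $\|W\|_\infty\leq Q$. By comparison with the free resolvent, the Hilbert--Schmidt norm of $1_I(H_W+Q+1)^{-1}$ is at most $C|I|^{1/2}$ for every interval $I$. Hence
$$
\sum_{|E_k|\leq M}\|1_I\psi_k\|^2\leq C|I|.
$$
By \eqref{ule}, each of these $\psi_k$ has half of its mass within a fixed distance of $x_k$. So a unit interval contains a bounded number of their centers. The left side of \eqref{dyn} is therefore at most
$$
C\sum_{|E_k|\leq M}e^{-\gamma_M(|x-x_k|+|y-x_k|)}\leq C'_Me^{-\gamma_M|x-y|/2}.
$$
The size of the spectrum is treated in Section \ref{size}.

\section{Pr\"ufer amplitude and double peaks}
\label{prufer}

After rescaling $x$ we may assume that $V_0$ has period $1$. Put $Q=\|V_0\|_\infty+1$. All potentials below are continuous and bounded by $Q$. Unless we say otherwise, constants $C,c>0$ depend only on $Q$ and $M$.

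Let $u$ be a nonzero real solution of $-u''+Vu=Eu$, $|E|\leq M$. We call
$$
r=\tfrac12\log(u^2+u'^2)
$$
its \emph{profile}. Since $r'=(1+V-E)uu'/(u^2+u'^2)$,
\begin{equation}
\label{lip}
|r'|\leq K:=Q+M+1.
\end{equation}
If $I$ is a unit interval and $x\in I$, then
\begin{equation}
\label{local}
|u(x)|^2+|u'(x)|^2\leq C_1\int_I|u|^2.
\end{equation}
To see this, choose $y_1,y_2$ in the two outer thirds of $I$ with $|u(y_i)|^2\leq3\int_I|u|^2$. Taylor's formula then bounds $u'(y_1)$, and \eqref{lip} carries the bound to $x$. Estimate \eqref{local} holds for complex solutions as well.

The \emph{cutoff} for an interval $[a,b]$, $b-a\geq2$, is a smooth function $0\leq\chi\leq1$ supported in $(a,b)$ and equal to $1$ on $[a+1,b-1]$, with $\chi',\chi''$ bounded by an absolute constant. Put $Z=[a,a+1]\cup[b-1,b]$. From $(H_V-E)(\chi u)=-\chi''u-2\chi'u'$ and \eqref{local} we get
\begin{equation}
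\label{cut}
\|(H_V-E)(\chi u)\|^2\leq C\int_Ze^{2r}\leq CC_1\int_Zu^2.
\end{equation}

We say that $r$ has a \emph{double peak of height $h$ and width $L$} if there are points $y_0<y_1<y_2<y_3<y_4\leq y_0+L$ such that
$$
r(y_1)>h+\max\{r(y_0),r(y_2)\},\qquad r(y_3)>h+\max\{r(y_2),r(y_4)\}.
$$
We write $\osc_Ir=\max_Ir-\min_Ir$, and we fix the function
$$
h(L)=160\log L.
$$

\begin{theorem}
\label{key}
There is a potential $V$ of the form \eqref{series}, with periodic partial sums and $\|V\|_\infty\leq Q$, which has the following properties. For every integer $M\geq1$ there are $\beta>0$ and $\ell\geq3$ with
\begin{equation}
\label{large}
h(\ell)\leq\beta\ell/100,
\end{equation}
such that every profile $r$ with $|E|\leq M$ satisfies
\begin{itemize}
\item[(i)] $\osc_Ir\geq\beta\ell$ for every interval $I$ of length $\ell$;
\item[(ii)] for $L\geq\ell$, it has no double peak of height $h(L)$ and width $L$.
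\end{itemize}
In addition,
\begin{itemize}
\item[(iii)] for infinitely many integers $L$ there is a $4L$-periodic potential within uniform distance $2L^{-2}$ of $V$.
\end{itemize}
\end{theorem}

Properties (i) and (ii) are invariant under translations. They also pass to uniform limits of potentials, because solutions depend continuously on the potential and a double peak is defined by strict inequalities. So they hold for every $W$ in the hull, with the same $\beta$ and $\ell$.

\smallskip
\noindent{\bf Remark.} For $E>0$ the derivative of $\frac12\log(Eu^2+u'^2)$ is at most $Q/(2\sqrt E)$ in modulus. So $\gamma_M$ must tend to $0$, and localization has to be started at infinitely many length scales. This difficulty is absent on the lattice.

\section{Uniform decay of eigenfunctions}
\label{decay}

Theorem \ref{key} is proved in the next section. Here we assume it and derive Theorem \ref{main}. That localization follows from an initial scale estimate and the absence of double resonances is the principle of multiscale analysis \cite{FS,DK}. In terms of profiles, the induction on scales becomes a single almost superadditive inequality.

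Fix $M$, a potential $W$ in the hull, and a profile $r$ with $|E|\leq M$. Put $\gamma=\gamma_M=\beta/32$.

\begin{lemma}
\label{osc}
For every interval $I$ with $|I|\geq\ell$ we have $\osc_Ir\geq2\gamma|I|$.
\end{lemma}

\begin{proof}
For $y_0\leq y_1\leq\dots\leq y_{2n}$ put
$$
\Sigma(y_0,\dots,y_{2n})=r(y_0)+2\sum_{i=1}^{2n-1}(-1)^ir(y_i)+r(y_{2n}).
$$
Let $T(I)$ be the maximum of $\Sigma(y_0,\dots,y_4)$ over such points in the closed interval $I$. Then
\begin{equation}
\label{Tosc}
\osc_Ir\leq T(I)\leq4\osc_Ir.
\end{equation}
For the first inequality, place $y_0$ or $y_4$ at a maximum point of $r$, and the other four points at a minimum point.

Let $I,I'$ be adjacent intervals of total length $L\geq\ell$. We claim that
\begin{equation}
\label{super}
T(I\cup I')\geq T(I)+T(I')-4h(L).
\end{equation}
Write the two maximizing sequences one after the other. Of the two points at the junction, keep the one where $r$ is larger. We get nine points with $\Sigma\geq T(I)+T(I')$.

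Now consider any sequence $y_0\leq\dots\leq y_{2n}$ in $I\cup I'$ with $n\geq3$. By (ii), one of the numbers
$$
r(y_2)-r(y_1),\quad r(y_2)-r(y_3),\quad r(y_4)-r(y_3),\quad r(y_4)-r(y_5)
$$
is at most $h(L)$. Delete the two points involved in it. They are neighbors, and neither is an end of the sequence. So the other points keep their coefficients, and $\Sigma$ drops by at most $2h(L)$. Two deletions reduce nine points to five, which proves \eqref{super}.

Let $t_k$ be the infimum of $T(I)/|I|$ over intervals of length $2^k\ell$. By (i), $t_0\geq\beta$. Since $h(2^k\ell)\leq(k+1)h(\ell)$, inequalities \eqref{super} and \eqref{large} give
$$
t_k\geq\beta-\frac{4h(\ell)}{\ell}\sum_{i\geq1}\frac{i+1}{2^i}=\beta-\frac{12h(\ell)}{\ell}\geq\frac\beta2.
$$
An interval with $|I|\geq\ell$ contains one of length $2^k\ell\geq|I|/2$. By \eqref{Tosc}, $\osc_Ir\geq\beta|I|/16$.
\end{proof}

The transfer matrix has determinant one, so $|r(x)-r(0)|\leq\log\|A_E(x)\|$. By the lemma, $\max_{0\leq x\leq L}\log\|A_E(x)\|\geq\gamma L$ for all $L\geq\ell$. Hence $\cL(E)\geq\gamma$.

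\begin{lemma}
\label{cone}
Suppose that $\limsup_{|x|\to\infty}r(x)/|x|\leq0$. Then $r$ attains its maximum at some point $x_*$, and
\begin{equation}
\label{coneeq}
r(z)\leq r(x_*)+2\gamma\ell-\gamma|z-x_*|,\qquad z\in\RR.
\end{equation}
\end{lemma}

\begin{proof}
Call $x$ \emph{exposed} if $r(y)\leq r(x)+\gamma|y-x|$ for all $y$. For each $z$, the function $r(y)-\gamma|y-z|$ attains its maximum at some point $x(z)$. This point is exposed by the triangle inequality, and
\begin{equation}
\label{dom}
r(z)\leq r(x(z))-\gamma|z-x(z)|.
\end{equation}

Suppose that $x$ and $x'=x+2L$ are both exposed, with $L\geq\ell$. On each of the intervals $[x-L,x]$ and $[x,x+L]$ we have $r\leq r(x)+\gamma L$. By Lemma \ref{osc}, each of them contains a point where $r\leq r(x)-\gamma L$. The same is true for $x'$. Of the two points found between $x$ and $x'$, keep the one where $r$ is smaller. By \eqref{large},
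$$
h(4L)\leq3h(L)\leq3\beta L/100<\gamma L.
$$
So we have a double peak of height $h(4L)$ and width $4L$, contrary to (ii).

Thus any two exposed points are within distance $2\ell$. By \eqref{dom}, $r(z)\to-\infty$ as $|z|\to\infty$. A maximum point $x_*$ of $r$ is exposed, so $|x(z)-x_*|\leq2\ell$. Now \eqref{dom} gives \eqref{coneeq}.
\end{proof}

We use the eigenfunction expansion theorem \cite[Section C.5]{S2}: the spectral measure of $H_W$ is carried by the set of those $E$ for which $-u''+Wu=Eu$ has a nonzero polynomially bounded solution. This solution may be taken real. By \eqref{local}, its profile satisfies the hypothesis of Lemma \ref{cone}. So $u\in L^2$, and the spectral measure is carried by the countable set of eigenvalues. Thus $H_W$ has an orthonormal basis of real eigenfunctions.

For a normalized eigenfunction, \eqref{local} gives $e^{2r(x_*)}\leq C_1$. So \eqref{coneeq} implies \eqref{ule}, with $C_M=C_1^{1/2}e^{2\gamma\ell}$. Theorem \ref{main} is reduced to Theorem \ref{key}.

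\section{Construction of the potential. Tilts, gaps and barriers}
\label{construction}

We add to $V_0$ harmonics of three kinds. The first kind destroys double peaks. The second opens narrow spectral gaps. The third moves these gaps slowly up and down, so that every energy falls into one of them at some places on the line.

An \emph{integer interval} is a closed nondegenerate interval with integer endpoints. Let $\lambda_n(V,I)$ be the $n$-th Dirichlet eigenvalue on $I$. By the min-max principle,
\begin{equation}
\label{minmax}
\lambda_n(V,I)\geq\frac{\pi^2n^2}{|I|^2}-Q,\qquad
\min_Iw\leq\lambda_n(V+w,I)-\lambda_n(V,I)\leq\max_Iw.
\end{equation}
We call $V$ \emph{$(L,\delta)$-separated} if
$$
|\lambda_n(V,I)-\lambda_m(V,I')|\geq\delta
$$
for all disjoint integer intervals with $\diam(I\cup I')\leq L$ and all $n,m\leq L^2$.

By \eqref{minmax}, adding $w$ reduces $\delta$ by at most the largest oscillation of $w$ on an interval of length $L$. Only the oscillation matters here, and not the size of $w$. This is what allows us to treat a new range of energies without harming the old ones.

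The first lemma is a Wegner type estimate, obtained by monotonicity as in \cite{St}. The idea of adjusting parameters of a deterministic potential to exclude resonances at all phases at once was used on the lattice, at large coupling, by Chulaevsky \cite{Ch}.

\begin{lemma}
\label{tilt}
Let $V$ have an integer period $L\geq6$. There is a harmonic $w$ of frequency $\pi/(2L)$ and amplitude at most $1/L$ such that $V+w$ is $(L,L^{-11})$-separated.
\end{lemma}

\begin{proof}
Identify $w=s\cos\frac{\pi x}{2L}+t\sin\frac{\pi x}{2L}$ with the point $(s,t)$ of the plane. Fix $I,I',n,m$ as in the definition, with $I$ to the left of $I'$. Let $z$ be the center of the convex hull of $I\cup I'$. The function $\varphi(x)=\sin\frac{\pi(x-z)}{2L}$ is a unit vector of our plane, and $\varphi'\geq1/L$ for $|x-z|\leq L/2$. Since $\dist(I,I')\geq1$,
$$
\min_{I'}\varphi-\max_I\varphi\geq1/L.
$$
By \eqref{minmax}, the difference $\lambda_m(V+w,I')-\lambda_n(V+w,I)$ grows at rate at least $1/L$ when $w$ moves in the direction $\varphi$. So the set where its modulus is below $L^{-11}$ meets each line of this direction in length at most $2L^{-10}$. Inside the disc of radius $1/L$ this set has area at most $4L^{-11}$.

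Up to translations by the period $4L$, there are at most $4L^4$ pairs $I,I'$. There are $L^4$ pairs $n,m$. The total excluded area is at most $16L^{-3}$, which is less than the area $\pi L^{-2}$ of the disc.
\end{proof}

Choose an integer $L_1\geq16$, divisible by $8$, with $6\Phi(1)/L_1<\min(\varepsilon,1)$. Put
$$
L_{j+1}=L_j^{14}.
$$

\begin{lemma}
\label{nopeak}
There is $L_*=L_*(Q,M,L_1)$ with the following property. Let $V$ be $(L_j,\frac12L_j^{-11})$-separated for all $j$, and let $L\geq L_*$. Then no profile with $|E|\leq M$ has a double peak of height $h(L)$ and width $L$.
\end{lemma}

\begin{proof}
Let $y_0,\dots,y_4$ form such a double peak. For large $L$ we have $h(L)\geq4K$, so by \eqref{lip} consecutive points are more than $4$ apart. Let $I$ and $I'$ be the largest integer intervals in $(y_0,y_2)$ and $(y_2,y_4)$. They are disjoint. If $\chi$ is the cutoff for $I$, then \eqref{lip}--\eqref{cut} give
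$$
\|(H_V-E)(\chi u)\|\leq Ce^{r(y_1)-h(L)},\qquad \|\chi u\|\geq ce^{r(y_1)}.
$$
Hence $|\lambda_n(V,I)-E|\leq CL^{-160}$ for some $n$. In the same way, $|\lambda_m(V,I')-E|\leq CL^{-160}$ for some $m$. By \eqref{minmax}, $n,m\leq CL\leq L^2$.

Take the least $j$ with $L_j\geq L$. If $L\geq L_1$, then $L_j\leq L^{14}$. Separation now gives $2CL^{-160}\geq\frac12L^{-154}$, which is false for large $L$.
\end{proof}

We turn to the gaps. It is classical that a small periodic perturbation opens a closed gap \cite{S1}, and limit periodic Cantor spectra were first built in this way \cite{Mo,AS}. We need more, because our gap has to survive the later applications of Lemma \ref{tilt}. Its size must be bounded below by a power of the period, whatever the periodic background is.

\begin{lemma}
\label{gap}
Let $J$ be a compact nondegenerate interval. There are $p_*$ and $R$, depending only on $Q$ and $J$, with the following property. Let $V$ have an integer period $p\geq p_*$, and let $0<\alpha\leq p^{-5}$. Then there are a point $E_J\in J$ and a $2p$-periodic harmonic $v$, of amplitude at most $\alpha$ and frequency at most $R$, such that
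$$
\dist(E_J,\spec H_{V+v})\geq\alpha/p.
$$
\end{lemma}

\begin{proof}
Take $M$ with $J\subset(-M,M)$. In this proof the constants depend on $Q$ and $J$, and $p$ is large.

We recall some Floquet theory \cite{Ea}. The discriminant $\Delta(E)$, the trace of $A_E(p)$, is entire of order $1/2$. Its zeros $z_1<z_2<\dots$ are real and simple. They are the eigenvalues of the problem $\psi(x+p)=i\psi(x)$, so
\begin{equation}
\label{zeros}
\bigl|z_n-\pi^2(n-\tfrac12)^2/p^2\bigr|\leq Q.
\end{equation}
The spectrum $\{|\Delta|\leq2\}$ consists of bands. On the $n$-th band $\Delta$ passes monotonically between $\pm2$ and vanishes at $z_n$. The integrated density of states increases by $1/p$ across each band. Its derivative is at least $c$ inside the bands, for $|E|\leq M$ \cite[Lemma 2.1]{DFL}. So the part of a band in $[-M,M]$ has length at most $C/p$.

\smallskip
\emph{Step 1: an isolated zero.} By \eqref{zeros}, the zeros and the band edges cut the middle third of $J$ into at most $Cp$ pieces. One piece has length at least $d=c/p$. If its interior misses the spectrum, take $v=0$ and let $E_J$ be its center.

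Otherwise this piece lies between a zero $z=z_k$ and an edge of the $k$-th band. This band is contained in $J$. Suppose that the piece lies to the left of $z$; the other case is symmetric. Let $b$ be the right edge of the band. By \eqref{zeros}, for $|E|\leq M$,
$$
\sum_{n:\ |E-z_n|\geq d/2}\frac1{|E-z_n|}\leq S:=Cp^2,
$$
and we may assume $S\geq2/d$. Put $D(E)=\Delta(E)/(E-z)$. Hadamard's factorization gives
$$
(\log|D|)'(E)=\sum_{n\neq k}\frac1{E-z_n}\leq S,\qquad z-1/S\leq E\leq b,
$$
because the zeros with $n<k$ are at distance at least $d/2$, and the terms with $n>k$ are negative. If $b-z\leq1/S$, it follows that
$$
\frac2{b-z}=|D(b)|\leq e^2|D(z-1/S)|\leq2e^2S.
$$
So in any case $b-z\geq e^{-2}/S$. Both edges are thus at distance at least $p^{-3}$ from $z$, and
\begin{equation}
\label{isolated}
|z_n-z|\geq p^{-3},\qquad n\neq k.
\end{equation}

\emph{Step 2: a resonant frequency.} Let $\psi$ be a solution at energy $z$ with $\psi(x+p)=i\psi(x)$ and $\int_0^{2p}|\psi|^2=1$. Put $f=\psi^2$, so that $f(x+p)=-f(x)$. All norms are now taken in $L^2(0,2p)$. By the Cauchy inequality, $2p\|f\|^2\geq1$. Summing over the unit integer intervals $I\subset[0,2p]$ and using \eqref{local}, we get
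$$
\|f'\|^2=4\int_0^{2p}|\psi|^2|\psi'|^2\leq4C_1\sum_I\Bigl(\int_I|\psi|^2\Bigr)^2\leq4C_1\|f\|^2.
$$
Put $R=\sqrt{8C_1}$ and $\hat f(\xi)=\int_0^{2p}fe^{-i\xi x}dx$ for $\xi\in\pi\ZZ/p$. By Parseval's identity,
$$
\sum_{|\xi|\leq R}|\hat f(\xi)|^2\geq\frac12\sum_\xi|\hat f(\xi)|^2\geq\frac12.
$$
Hence $|\hat f(\xi)|\geq cp^{-1/2}$ for some $|\xi|\leq R$, and this $\xi$ is an odd multiple of $\pi/p$. One of the functions $g=\cos\xi x$, $g=\sin\xi x$ therefore satisfies
$$
\kappa:=\Bigl|\int_0^{2p}g\psi^2\Bigr|\geq\frac2p,\qquad \int_0^{2p}g|\psi|^2=0.
$$
The last equality holds because $|\psi|^2$ has period $p$, while $g(x+p)=-g(x)$. We take $v=\alpha g$ and $E_J=z$.

\smallskip
\emph{Step 3: splitting.} Let $B$ be $-d^2/dx^2+V$ on $[0,2p]$ with antiperiodic boundary conditions. Its eigenvalues are the $z_n$, each of multiplicity two. Let $\Pi$ be the eigenprojection at $z$. The functions $\psi,\bar\psi$ form an orthonormal basis of its range, since $\int_0^{2p}f=0$. By Step 2, the eigenvalues of $\Pi v\Pi$ on this range are $\pm\alpha\kappa$.

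Let $|E-z|<\alpha/p$. By \eqref{isolated}, the compression of $B+v-E$ to the range of $1-\Pi$ has $2k-2$ negative eigenvalues and an inverse of norm at most $2p^3$. The corresponding Schur complement differs from $\Pi v\Pi$ by less than
$$
\alpha/p+2p^3\alpha^2\leq2\alpha/p\leq\alpha\kappa.
$$
So it is invertible and has one negative eigenvalue. Therefore $E$ lies strictly between the antiperiodic eigenvalues of $V+v$ with numbers $2k-1$ and $2k$. By Floquet theory for the period $2p$, the open interval between them is a gap of $H_{V+v}$.
\end{proof}

The next lemma is the familiar fact that a local spectral gap acts as a barrier.

\begin{lemma}
\label{barrier}
For $\eta>0$ there are $\rho>0$ and $s_*$, depending only on $Q,M,\eta$, with the following property. Let $|E|\leq M$ and $s\geq s_*$. Suppose that
$$
\|(H_V-E)f\|\geq\tfrac12\eta\|f\|
$$
for all $C^2$ functions $f$ supported in $I=[y-s,y+s]$. Then $\osc_Ir\geq\rho s$ for every profile at energy $E$.
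\end{lemma}

\begin{proof}
Put $\mu_n=\int_{y-n}^{y+n}u^2$. For $1\leq n\leq s-1$ take $f=\chi u$, where $\chi$ is the cutoff for $[y-n-1,y+n+1]$. By \eqref{cut}, $\eta^2\mu_n\leq C(\mu_{n+1}-\mu_n)$. With $n=\lfloor s\rfloor$, this and \eqref{local} give
$$
2n\,e^{2\max_Ir}\geq\mu_n\geq(1+\eta^2/C)^{n-1}C_1^{-1}e^{2r(y)}.
$$
So $\rho=\frac14\log(1+\eta^2/C)$ works for large $s$.
\end{proof}

To cover a range of energies by shifted gaps, and to place the shifted potentials in long consecutive blocks, is an idea of Avila \cite{A}. It was adapted to $\RR$ in \cite{DFL}. We produce the shifts with one slow harmonic, as in the adiabatic models of \cite{FK}. This preserves both analyticity and separation.

\begin{proof}[Proof of Theorem \ref{key}]
We define potentials $V_j$ of period $4L_j$ by
$$
V_1=V_0+w_1,\qquad V_{j+1}=V_j+v_j+w_{j+1}.
$$
The harmonic $v_j$ is specified below, and $L_{j+1}$ is always one of its periods. The harmonic $w_{j+1}$ comes from Lemma \ref{tilt}, applied to $V_j+v_j$ with $L=L_{j+1}$. Likewise $w_1$ comes from $V_0$ with $L=L_1$. Thus $w_j$ has amplitude at most $1/L_j$, and $V_j$ is $(L_j,L_j^{-11})$-separated.

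\smallskip
\emph{Choice of the $v_j$.} The steps are grouped into rounds $M=1,2,\dots$. Round $M$ begins when $V_{j_M}$ has been built, where $j_1=1$. Put $\tau_M=L_{j_M}^{-2}$, and cover $[-M,M]$ by finitely many intervals $J$ of length $\tau_M$. Take $p_*$ and $R$ in Lemma \ref{gap} valid for all of them. The round has four parts.

(a) Take $v_j=0$ until $L_j\geq\max\{p_*,\Phi(R)\}$.

(b) Spend one step on each $J$. At this step, $v_j$ and $E_J$ come from Lemma \ref{gap}, applied to $V_j$ with $p=4L_j$ and $\alpha=L_j^{-12}$. The period $8L_j$ of $v_j$ divides $L_{j+1}$. Put $\eta=L_i^{-13}/8$, where $i$ is the last of these steps. Take $\rho,s_*$ from Lemma \ref{barrier}, and put $\beta=\rho\eta/8$.

(c) Take $v_j=0$ until we reach an index $k>i$ for which $\Lambda=L_{k+1}$ and $\ell=2\Lambda$ satisfy
\begin{equation}
\label{wait}
\eta\Lambda/4\geq\max\{2,s_*\},\qquad \ell\geq L_*(Q,M,L_1),\qquad h(\ell)\leq\beta\ell/100.
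\end{equation}
This is possible because $\eta$, $s_*$ and $\beta$ are already fixed.

(d) Take $v_k=\tau_M\cos(2\pi x/\Lambda)$, and put $j_{M+1}=k+1$.

\smallskip
\emph{Convergence.} The $w_j$ and the harmonics from (d) have frequencies below $1$. By (a), a harmonic from (b) contributes at most $1/L_j$ to the weighted sum in \eqref{series}. So this sum is at most
$$
3\Phi(1)\sum_jL_j^{-1}\leq6\Phi(1)/L_1<\min(\varepsilon,1).
$$
The same bound holds at every finite stage, so all our potentials are indeed bounded by $Q$. Put $V=\lim V_j$. Then
\begin{equation}
\label{tail}
\|V-V_{j_M}\|_\infty\leq\sum_{N\geq M}\tau_N+\sum_{j\geq j_M}(L_j^{-12}+L_j^{-14})\leq2L_{j_M}^{-2}.
\end{equation}
This proves (iii). Inequality \eqref{large} is part of \eqref{wait}.

\smallskip
\emph{Proof of} (ii). On an interval of length $L_j$, the oscillation of $v_j$ is at most $2L_j^{-12}$ in case (b). In case (d) it is at most $2\pi\tau_ML_j/L_{j+1}\leq L_j^{-13}$. The oscillation of $w_{j+1}$ is at most $2L_j^{-14}$. So on an interval of length $L_n$ the oscillation of $V-V_n$ is at most
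$$
\sum_{j\geq n}3L_j^{-12}\leq\tfrac12L_n^{-11}.
$$
Hence $V$ is $(L_n,\frac12L_n^{-11})$-separated for every $n$. Since $\ell\geq L_*$, Lemma \ref{nopeak} gives (ii).

\smallskip
\emph{Proof of} (i). We keep the notation of round $M$. If $J$ was treated at step $j$, then $E_J$ is at distance at least $L_j^{-13}/4$ from the spectrum of $H_{V_j+v_j}$. No harmonic of type (d) enters $V_k-V_j-v_j$, so its norm is at most $2L_j^{-14}\leq L_j^{-13}/8$. Therefore
\begin{equation}
\label{survive}
\dist(E_J,\spec H_{V_k})\geq\eta\quad\text{for all }J.
\end{equation}
By \eqref{tail} for the round $M+1$, and by \eqref{wait},
$$
\|V-V_k-v_k\|_\infty\leq\Lambda^{-1}+2\Lambda^{-2}\leq\eta/4.
$$

Let $|E|\leq M$, and let $I$ be an interval of length $\ell=2\Lambda$. Choose $J$ containing $E$, so that $|E-E_J|\leq\tau_M$. The middle half of $I$ is a full period of $v_k$. It contains a point $y$ with $v_k(y)=E-E_J$. Put $s=\eta\Lambda/4$. Then $[y-s,y+s]\subset I$, and on this interval $|v_k(x)-v_k(y)|\leq2\pi\tau_Ms/\Lambda\leq\eta/4$. Hence
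$$
|(V(x)-E)-(V_k(x)-E_J)|\leq\eta/2,\qquad |x-y|\leq s.
$$
Together with \eqref{survive}, this verifies the hypothesis of Lemma \ref{barrier}. We conclude that $\osc_Ir\geq\rho s=\beta\ell$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Periodic approximation and the size of the spectrum. Several variables}
\label{size}

We finish the proof of Theorem \ref{second}. Fix $M$. Let $L$ be large, and let $P$ be a $4L$-periodic potential with $\|V-P\|_\infty\leq2L^{-2}$, as in (iii). Let $\psi_k$ be an eigenfunction of $H_V$ with $|E_k|\leq M$. Its center lies in some interval $[4Ln,4L(n+1)]$. Let $\chi$ be the cutoff for $[4L(n-1),4L(n+2)]$. By \eqref{ule} and \eqref{cut},
$$
\|(H_P-E_k)(\chi\psi_k)\|\leq3L^{-2}\|\chi\psi_k\|.
$$
So $E_k$ is within $3L^{-2}$ of one of the numbers $\lambda_m(P,[0,12L])$. By \eqref{minmax}, at most $CL$ of these numbers lie below $M+1$. The eigenvalues are dense in the spectrum, so
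$$
|\spec H_V\cap(-M,M)|\leq C/L.
$$
Letting $L\to\infty$, we see that the spectrum has measure zero.

The translates of an eigenfunction by long almost periods of $V$ form a singular Weyl sequence. So every eigenvalue belongs to the essential spectrum. Having finite multiplicity, it cannot be isolated. Theorem \ref{second} is proved.

\smallskip
\noindent{\bf Remark.} The result extends to $\RR^d$ by separation of variables. Every element of the hull of $V(x_1)+\dots+V(x_d)$ has the form $W_1(x_1)+\dots+W_d(x_d)$, with $W_i$ in the hull of $V$. Products of one-dimensional eigenfunctions form an orthonormal basis. Since each $H_{W_i}\geq-Q$, a bound on the total energy bounds the energy of each factor. So in every dimension there are arbitrarily small entire limit periodic potentials for which \eqref{ule} holds throughout the hull.

\end{document}
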